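\documentclass[10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wkp}{\mathsf{p}}
\newcommand{\wkq}{\mathsf{q}}
\newcommand{\tens}{\otimes}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\CSP}{CSP}

\begin{document}

\title{Quantum families of maps and a dichotomy for entangled constraint satisfaction with constants}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
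We decide which entangled constraint satisfaction problems with constants are decidable. If a finite template with constants has bounded width, its entangled problem is the classical one and is solvable in polynomial time. We prove that in every other case the entangled problem is undecidable. This holds for all domains and arities, in the finite dimensional, approximate and commuting operator models. The proof rests on composition of quantum families of maps. It includes the undecidability of linear system games modulo every prime.
\end{abstract}

\maketitle

\section{Introduction}

Consider a finite set $A$ carrying some relations, and a system of constraints written with these relations. If a map $A^n\to A$ preserves the relations, it turns any $n$ solutions of the system into another solution. Such maps are called polymorphisms, and a composition of polymorphisms is again one. Much of the theory of constraint satisfaction grows from this remark, including the description of the problems solvable by local propagation (those of \emph{bounded width}, \cite{BK14}) and the dichotomy of A.~Bulatov and D.~Zhuk (\cite{Bul,Zhuk}). Both theorems are proved for templates with \emph{constants}, that is, with constraints prescribing the value of a variable.

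Entanglement replaces the value of a variable by a projective measurement (\cite{MR,ABSZ}). W.~Slofstra discovered that solvability can then be undecidable, already for linear equations modulo $2$ (\cite{Slo19,Slo20}). This raises the problem of finding the templates for which it is decidable. We solve it for all templates with constants: \emph{the entangled problem is decidable if and only if the template has bounded width} (Theorem \ref{main}).

The ``if'' part is known, since bounded width leaves no room for a quantum advantage (\cite{BZ,Cia}). A.~Bulatov and S.~\v{Z}ivn\'y also showed that every other template has an instance solvable by operators but not classically (\cite{BZ}). Undecidability has been established for particular classes. These include the Boolean templates (\cite{AKS,PS,CM}), templates whose quantum polymorphisms satisfy a commutativity condition (\cite{CJM,CDZ}), certain graphs coming from association schemes (\cite{CHJKM}), and complete graphs (\cite{KN}, see also \cite{Culf}). We assume nothing about the quantum polymorphisms. As far as we know, even the case of linear equations modulo an odd prime is new. For these, operator solutions of classically unsolvable systems were constructed in \cite{SZ}.

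Our method comes from the work of P.~M.~So{\l}tan \cite{Sol} on quantum families of maps, a notion due to S.~L.~Woronowicz (\cite{Wor}). So{\l}tan observed that quantum families can be composed, and that the totality of families preserving a given structure inherits its algebraic properties from this operation. We apply the idea to families of maps $A^n\to A$, the quantum polymorphisms of \cite{CJM,CDZ}. Composition enters twice. It improves partial absorption to complete absorption, and it forces certain complementary subspaces to be orthogonal. The combinatorial outline, namely absorption and Prague instances, is that of L.~Barto and M.~Kozik (\cite{BK12,BK14}). Relations of higher arity defined in the course of the classical arguments need not be preserved by quantum polymorphisms, so we arrange matters to use invariance of binary relations only.

The paper is organized in the following way. Section \ref{sol} fixes the terminology and reduces the problem to binary templates. In Section \ref{lin} we transfer Slofstra's theorem to odd primes. Section \ref{pol} introduces quantum polymorphisms and a criterion of undecidability. The criterion is applied to linked relations in Section \ref{abs} and to Latin squares in Section \ref{lat}. In Section \ref{loc} we show that local propagation succeeds whenever the criterion fails, and deduce the dichotomy. Classically, constants can be introduced without loss of generality. The last section shows that here they cannot, and that our statement is false without them. We do not classify all templates without constants.

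\section{Quantum solutions}\label{sol}

A \emph{template} $\bA$ is a finite set $A$, with $|A|\geq2$, together with finitely many relations $R\subset A^k$. It \emph{has constants} if each $\{a\}$ is among the relations. It is \emph{binary} if all arities are at most $2$. In that case we identify a unary relation $B$ with $\{(b,b):b\in B\}$. An \emph{instance} consists of a finite set $V$ of variables and finitely many constraints $(v_1,\ldots,v_k;R)$.

All von Neumann algebras below are non zero. A \emph{measurement} in such an algebra $N$ is a family $P=(P_a)_{a\in A}$ of projections with sum $1$. We put $P_B=\sum_{a\in B}P_a$ for $B\subset A$.

\begin{defn}
A \emph{quantum solution} of an instance in $N$ is a family of measurements $(P^v)_{v\in V}$ such that for each constraint $(v_1,\ldots,v_k;R)$
\begin{enumerate}
\item\label{s1} $P^{v_1}_{a_1}\cdots P^{v_k}_{a_k}=0$ whenever $(a_1,\ldots,a_k)\notin R$,
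\item the measurements $P^{v_1},\ldots,P^{v_k}$ commute.
\end{enumerate}
For a binary template, a family satisfying \eqref{s1} is called a \emph{weak solution}.
\end{defn}

These are the oracular and the non oracular quantum homomorphisms of the literature. For $N=\CC$ both are classical solutions. By a \emph{model} $\cN$ we shall mean one of the following four classes of von Neumann algebras: the finite dimensional ones, those embeddable in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor, those with a faithful normal tracial state, and all of them. The first three correspond to finite dimensional, approximate and commuting operator strategies (cf.~\cite{KPS}). Each model is closed under unital von Neumann subalgebras, non zero corners and tensoring with matrix algebras.

We write $\CSP_\cN(\bA)$ for the set of instances with a quantum solution in some $N\in\cN$, and $\CSP^w_\cN(\bA)$ for the analogous set defined by weak solutions.

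A pair $(P,Q)$ of measurements \emph{respects} $S\subset A^2$ if $P_aQ_b=0$ for all $(a,b)\notin S$. We compose relations from left to right and write
\[
B+S=\{b:(a,b)\in S\text{ for some }a\in B\},\qquad a+S=\{a\}+S.
\]

\begin{lem}\label{resp}
\noindent\begin{enumerate}
\item\label{resp1} If $(P,Q)$ respects $S$ and $S'$, then it respects $S\cap S'$, and $(Q,P)$ respects $S^{-1}$. If moreover $(Q,Q')$ respects $T$, then $(P,Q')$ respects $S\circ T$.
\item\label{resp2} Let $\varphi,\psi$ be partial functions on $A$. If $(P,Q)$ respects $\{(a,b):\varphi(a)=\psi(b)\}$, then $P_{\varphi^{-1}(\gamma)}=Q_{\psi^{-1}(\gamma)}$ for every $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{resp1} only the last claim needs an argument, and it follows from $P_aQ'_c=\sum_b(P_aQ_b)(Q_bQ'_c)$. In \eqref{resp2} each of the two projections is equal to their product.
\end{proof}

The \emph{consistency test} for an instance of a binary template runs as follows. For $v,w\in V$ let $S_{vw}$ be the set of pairs $(a,b)$ allowed as values of $(v,w)$ by all constraints on $(v,w)$ and on $(w,v)$. If $v=w$ we also require $a=b$. Then replace $S_{vw}$ by $S_{vw}\cap(S_{vz}\circ S_{zw})$, for any $v,w,z$, until nothing changes. The instance is accepted if no $S_{vw}$ is empty.

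The test takes polynomial time. By Lemma \ref{resp} any weak solution respects all the relations produced, so an instance with a weak solution is accepted.

We shall quote one result about bounded width. A \emph{weak near unanimity} operation is an idempotent operation $f$ with $f(y,x,\ldots,x)=f(x,y,x,\ldots,x)=\cdots=f(x,\ldots,x,y)$.

\begin{thm}[\cite{BK14}, see also \cite{BKW}]\label{bw}
A template with constants has bounded width if and only if it has weak near unanimity polymorphisms of all arities $n\geq3$. For a binary template with constants this holds if and only if every instance accepted by the consistency test has a classical solution.
\end{thm}

\begin{prop}\label{bin}
For every template $\bA$ with constants there is a binary template $\bA'$ with constants such that $\CSP_\cN(\bA)$ and $\CSP^w_\cN(\bA')$ reduce to each other in polynomial time. The reductions also preserve classical solvability. The template $\bA'$ has bounded width if and only if $\bA$ does.
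\end{prop}

\begin{proof}
The set underlying $\bA'$ is the disjoint union of $A$ and of all relations $R$ of $\bA$. We call these sets its parts. The relations of $\bA'$ are the constants and the graphs of the coordinate projections $R\to A$.

Given an instance of $\bA$, introduce a variable for each constraint $(v_1,\ldots,v_k;R)$ and join it to $v_i$ by the $i$-th projection. By Lemma \ref{resp}\eqref{resp2} a weak solution assigns to the new variable precisely a joint measurement of $P^{v_1},\ldots,P^{v_k}$ supported on $R$.

Conversely, each constraint of an instance of $\bA'$ confines its variables to certain parts. If these requirements conflict, we output a variable with two different constants. Otherwise we replace each variable confined to $R\subset A^k$ by $k$ variables constrained by $R$. Projection constraints become identifications of variables, and constants become tuples of constants. Both translations preserve solvability in every $N$, in both directions.

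A weak near unanimity polymorphism of $\bA'$ restricts to one of $\bA$. One of $\bA$ extends to $\bA'$, coordinatewise on each part and by a fixed value on tuples meeting several parts. Theorem \ref{bw} gives the last statement.
\end{proof}

\section{Linear systems}\label{lin}

Let $p$ be a prime, $\ZZ_p=\ZZ/p\ZZ$ and $\zeta=e^{2\pi i/p}$. A \emph{linear system} over $\ZZ_p$ is a finite list of equations $\sum_{v\in V_e}m_{e,v}x_v=b_e$. An \emph{operator solution} in $N$ consists of unitaries $X_v$ with $X_v^p=1$ such that for each $e$ the $X_v$ with $v\in V_e$ commute and $\prod_{v\in V_e}X_v^{m_{e,v}}=\zeta^{b_e}$. Zero coefficients are allowed, so an equation may express commutation alone. Our source of undecidability is the following theorem (see \cite{CLS,KPS} for the translation from strategies to operator solutions).

\begin{thm}[\cite{Slo19,Slo20}]\label{slo}
For each model $\cN$ it is undecidable whether a linear system over $\ZZ_2$ has an operator solution in some $N\in\cN$.
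\end{thm}

To pass to odd primes we must impose relations on variables which do not commute. Let $r$ be a word in the variables and their inverses. Once the variables are given values of order dividing $p$, we denote by $r(k)$ the product obtained by raising \emph{every letter} to the power $k\in\ZZ_p$. Families of relations $r(k)=1$ appear in the presentations of Bestvina--Brady groups found by W.~Dicks and I.~Leary (\cite{DL}), which suggested the next lemma. Its proof also uses Fell's absorption principle.

\begin{lem}\label{gadget}
From a word $r$ one can compute a linear system, in the variables of $r$ and some new ones, with the following properties.
\begin{enumerate}
\item\label{g1} Every operator solution satisfies $r(1)=1$.
\item\label{g2} Let the variables of $r$ have unitary values in $N$, of order dividing $p$, which generate a finite group and satisfy $r(k)=1$ for all $k$. Then for some $d$ these values, tensored with $1$, extend to an operator solution in $N\tens M_d$.
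\end{enumerate}
\end{lem}

\begin{proof}
Let $x_1,\ldots,x_n$ be the letters of $r$. In equations an inverse letter is read with a minus sign. Introduce variables $x_i',z_i,s_i,t_i$ with $i$ taken modulo $n$. Require each $x_i'$ to commute with each $x_j$, and impose
\[
z_i=x_i+x_i',\qquad s_{i+1}=s_i+x_i',\qquad t_{i+1}=t_i+z_i.
\]
We denote values by the corresponding capital letters.

Ad \eqref{g1}. We have $X_i'=S_i^{-1}S_{i+1}$, so $X_1'\cdots X_n'=1$. Likewise $Z_1\cdots Z_n=1$. It remains to note that $Z_1\cdots Z_n=(X_1\cdots X_n)(X_1'\cdots X_n')$.

Ad \eqref{g2}. Let $F$ be the free product of $n$ copies of $\ZZ_p$ with generators $g_i$, and let $\pi$ be its representation with $\pi(g_i)=X_i$. Put $h_m(k)=g_1^k\cdots g_m^k$ and define an endomorphism $\vartheta$ of $F$ by
\[
\vartheta(g_i)=h_{i-1}(1)\,g_i\,h_{i-1}(1)^{-1}.
\]
Multiplying out gives $\vartheta(h_m(k))=h_m(k+1)h_m(1)^{-1}$, and by induction
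\begin{equation}\label{rot}
\vartheta^j(h_m(k))=h_m(k+j)h_m(j)^{-1}.
\end{equation}
The elements $h_m(1)$ generate $F$, so $\vartheta^p=\mathrm{id}$. The subgroup $K=\bigcap_j\vartheta^{-j}(\ker\pi)$ is normal, $\vartheta$-invariant and of finite index. By \eqref{rot} and the assumption it contains $h_n(1)$.

Form the finite group $\Lambda=(F/K)\rtimes\langle s\rangle$, where $s^p=1$ and $s^{-1}gs=\vartheta(g)$. The element $\sigma_i=s\,h_{i-1}(1)$ commutes with $g_i$. Moreover $\sigma_{i+1}=\sigma_ig_i$ and $\sigma_{n+1}=\sigma_1$. In particular $\sigma_i^p=1$ for all $i$.

Let $\lambda$ be the left regular representation of $\Lambda$. Let $W\in N\tens B(\ell^2\Lambda)$ be the diagonal unitary with entry $\pi(g)$ at $gs^j$, for $g\in F/K$. Then $W(1\tens\lambda(g_i))W^*=X_i\tens\lambda(g_i)$. Hence
\[
X_i'=1\tens\lambda(g_i),\qquad S_i=1\tens\lambda(\sigma_i),\qquad Z_i=WX_i'W^*,\qquad T_i=WS_iW^*
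\]
is the required extension.
\end{proof}

We shall say that the system of Lemma \ref{gadget} \emph{imposes} $r$. Several words can be imposed at once, with separate new variables and separate matrix factors.

\begin{thm}\label{linp}
For each prime $p$ and each model $\cN$ it is undecidable whether a linear system over $\ZZ_p$ has an operator solution in some $N\in\cN$.
\end{thm}

\begin{proof}
By Theorem \ref{slo} we may take $p$ odd. We begin with a construction depending on $p$ only.

Let $G$ be the alternating group on $\{0,1\}\times\ZZ_p$, represented by permutation matrices. It is a non abelian simple group, so its elements of order $p$ generate it. We claim that the tuples $(g,g^2,\ldots,g^{p-1})$, for $g$ of order $p$, generate $G^{p-1}$. They generate a subgroup which projects onto each factor. By the standard consequence of Goursat's lemma, such a subgroup is everything unless two coordinates are related by an automorphism of $G$. That automorphism would send every $g$ of order $p$ to $g^m$, for a fixed $m\not\equiv0,1$. Applying it to $hgh^{-1}$, with $h$ of order $p$, we find that $h^{m-1}$ commutes with all $g^m$. This is impossible, as $G$ has trivial centre.

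Let $S\in G$ be the shift $(i,j)\mapsto(i,j+1)$. Let $D$ be the transposition of $(0,0)$ and $(1,0)$, and put $Y=DSD^{-1}$. All coordinates of $(Y^kS^{-k})_{k=1}^{p-1}$ are non trivial, so this element normally generates $G^{p-1}$. Take variables $y,s$ with values $Y,S$, and a variable $z_g$ with value $g$ for each $g\in G$ of order $p$. We have shown that there is a word $u$, a product of conjugates of $(ys^{-1})^{\pm1}$ by words in the $z_g$, such that
\begin{equation}\label{uk}
u(k)=S\qquad(k\neq0).
\end{equation}

Now let $\cL$ be a system over $\ZZ_2$ and let $\Gamma$ be its solution group. It is generated by involutions, one for each variable and a central one $J$. For each equation its variables commute and their product, with the given exponents, is $J^{b_e}$. Operator solutions of $\cL$ are the representations of $\Gamma$ sending $J$ to $-1$. We write all relators, including the squares of the generators, as positive words. The generators occurring in any one relator commute in $\Gamma$.

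The system $\cL'$ over $\ZZ_p$ has the variables $s,c,d,z_g$ and a variable $y_a$ for each generator $a$ of $\Gamma$, where $y_J=y$. It contains the equation $c=1$, so that $c$ has value $\zeta$, and it imposes the words
\begin{gather}
y_{a_1}s^{-1}\cdots y_{a_m}s^{-1}\qquad(a_1\cdots a_m\text{ a relator of }\Gamma),\label{w1}\\
u\,d\,u^{-1}d^{-1}c.\label{w2}
\end{gather}

Suppose that $\cL'$ has an operator solution in $N$. By \eqref{w1}, sending $a$ to the value of $y_as^{-1}$ defines a unitary representation of $\Gamma$. If it sent $J$ to $1$, we would have $u(1)=1$, and \eqref{w2} would give $\zeta=1$. So the spectral projection of $J$ at $-1$ is non zero, and $\cL$ has a solution in the corresponding corner of $N$.

Suppose next that $\pi$ is a representation of $\Gamma$ in $N$ with $\pi(J)=-1$. The formula
\[
\rho(a)=\frac12\begin{pmatrix}1+\pi(a)&1-\pi(a)\\1-\pi(a)&1+\pi(a)\end{pmatrix}
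\]
defines a representation equivalent to $1\oplus\pi$. Let $D_a\in N\tens M_2\tens M_p$ be block diagonal, with $\rho(a)$ in position $0\in\ZZ_p$ and $1$ elsewhere. Note that $D_J=D$. Give $s$ and $z_g$ their previous values, and give $y_a$ the value $Y_a=D_aSD_a^{-1}$. For $k\neq0$ the matrix $Y_a^kS^{-k}$ is block diagonal, with $\rho(a)$ in position $0$, with $\rho(a)^{-1}=\rho(a)$ in position $k$, and $1$ elsewhere. Thus every word $r$ in \eqref{w1} has $r(k)=1$ for all $k$. Its letters lie in the wreath product of a finite abelian group with $\ZZ_p$.

Give $d$ the value $C$, the diagonal matrix with entry $\zeta^j$ at $(i,j)$. Then $SC^kS^{-1}C^{-k}=\zeta^{-k}$. By \eqref{uk} the word \eqref{w2} also satisfies $r(k)=1$ for all $k$, and its letters lie in a finite group of monomial matrices. Lemma \ref{gadget}\eqref{g2} now provides a solution of $\cL'$ in a matrix algebra over $N$. So $\cL\mapsto\cL'$ reduces the problem of Theorem \ref{slo} to ours.
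\end{proof}

\section{Quantum polymorphisms}\label{pol}

From here until the end of the proof of Theorem \ref{cons}, $\bA$ is a fixed binary template with constants. Index sets $I,J$ are finite and non empty. For $x,y\in A^I$ we write $(x,y)\in S^I$ if $(x_i,y_i)\in S$ for all $i$.

In the language of \cite{Sol}, a quantum family of maps $A^I\to A$ is a morphism $\Psi\in\Mor(\C(A),\C(A^I)\tens N)$. Writing $\Psi(\delta_a)=\sum_x\delta_x\tens t_a(x)$, we see that it amounts to a family of measurements $t=(t(x))_{x\in A^I}$. We let $N$ act on a Hilbert space $H_t\neq0$. The family \emph{preserves} $S\subset A^2$ if $(t(x),t(y))$ respects $S$ whenever $(x,y)\in S^I$.

\begin{defn}
\noindent\begin{enumerate}
\item A \emph{quantum polymorphism} of arity $I$ is a quantum family of maps $A^I\to A$ which preserves the relations of $\bA$.
\item A relation $S\subset A^2$ is \emph{invariant} if all quantum polymorphisms preserve it. A set $B\subset A$ is \emph{invariant} if $t_B(x)=1$ for all quantum polymorphisms $t$ and all $x\in B^I$.
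\end{enumerate}
\end{defn}

By Lemma \ref{resp} invariant relations are closed under intersection, inversion and composition. The diagonal is invariant, and so are all singletons, because $\bA$ has constants. If $B,B'$ and $S$ are invariant, then so are $B\cap B'$, $B\times B'$ and $B+S$. For the last one, given $y\in(B+S)^I$, choose $x\in B^I$ with $(x,y)\in S^I$ and use $t_b(y)=t_B(x)t_b(y)$. These rules will be applied without comment.

New quantum polymorphisms arise in two ways. For $\sigma:I\to J$, the \emph{minor} $t^\sigma$ of arity $J$ is given by $t^\sigma(x)=t(x\circ\sigma)$. Secondly, we can compose, as in \cite[Section 3]{Sol}. We need the following case. If $t$ and $s$ are binary, then
\begin{equation}\label{comp}
(t\vartriangle s)_a(x,y)=\sum_bt_a(b,y)\tens s_b(x,y)
\end{equation}
is a family on $H_t\tens H_s$, corresponding to the operation $t(s(x,y),y)$. It is a quantum polymorphism. Indeed, let $(x,x'),(y,y')\in S$ for a relation $S$ of $\bA$. If a term $t_a(b,y)t_{a'}(b',y')\tens s_b(x,y)s_{b'}(x',y')$ is non zero, then $(b,b')\in S$, and consequently $(a,a')\in S$.

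\begin{defn}
A \emph{decoding} consists of a prime $p$ and a rule which assigns to each quantum polymorphism $t$, of any arity $I$, commuting unitaries $(U_i(t))_{i\in I}$ in the von Neumann algebra generated by $t$, so that
\[
U_i(t)^p=1,\qquad\prod_{i\in I}U_i(t)=\zeta,\qquad U_j(t^\sigma)=\prod_{\sigma(i)=j}U_i(t).
\]
\end{defn}

The next proposition is the usual long code reduction (cf.~\cite{BBKO,CJM}).

\begin{prop}\label{hard}
If $\bA$ has a decoding, then $\CSP^w_\cN(\bA)$ is undecidable for each model $\cN$.
\end{prop}

\begin{proof}
Let $\cL$ be a linear system over $\ZZ_p$. For an equation $e$ let $I_e\subset\ZZ_p^{V_e}$ be the set of its classical solutions. We may assume $I_e\neq\emptyset$, for otherwise $\cL$ has no operator solution. For a variable $v$ put $I_v=\ZZ_p$, and for $v\in V_e$ let $\sigma_{e,v}:I_e\to I_v$ be evaluation at $v$.

For each of these index sets $I$ take a separate copy of $A^I$ as a set of variables. Add the constraint $(x,y;S)$ for every relation $S$ of $\bA$ and every $(x,y)\in S^I$. Finally identify $x\in A^{I_v}$ with $x\circ\sigma_{e,v}\in A^{I_e}$. A weak solution of this instance in $N$ is the same as a collection of quantum polymorphisms $t^e,t^v$ in $N$ with $t^v=(t^e)^{\sigma_{e,v}}$.

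An operator solution of $\cL$ has joint spectral projections $(E_i)_{i\in I}$ for each $I=I_e$ or $I_v$. The formula $t_a(x)=\sum_{i:x_i=a}E_i$ then gives a weak solution. Conversely, given a weak solution, put
\[
X_v=\prod_{c\in\ZZ_p}U_c(t^v)^c.
\]
For $v\in V_e$ we have $X_v=\prod_{i\in I_e}U_i(t^e)^{i(v)}$. So these unitaries commute, and $\prod_vX_v^{m_{e,v}}=\prod_iU_i(t^e)^{b_e}=\zeta^{b_e}$. The result follows from Theorem \ref{linp}.
\end{proof}

A quantum polymorphism need not contain any classical map. It does, however, contain many valued maps, one for each vector.

\begin{defn}
A \emph{multioperation} is a map $f$ from some $A^I$ to the non empty subsets of $A$ with the following property: if $S$ is invariant, $(x,y)\in S^I$ and $a\in f(x)$, then $(a,b)\in S$ for some $b\in f(y)$.
\end{defn}

If $t$ is a quantum polymorphism and $0\neq\xi\in H_t$, then
\[
t^\xi(x)=\{a:t_a(x)\xi\neq0\}
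\]
is a multioperation, because $t_a(x)\xi=\sum_bt_a(x)t_b(y)\xi$.

Taking $S=B\times B$ we see that a multioperation satisfies $f(x)\subset B$ for invariant $B$ and $x\in B^I$. In particular $f(a,\ldots,a)=\{a\}$. Multioperations $f,g$ of arities $I,J$ can be composed as well. For $x=(x_i)_{i\in I}$ with $x_i\in A^J$ we let $(f*g)(x)$ be the union of the sets $f(b)$ over all $b\in\prod_ig(x_i)$. This is a multioperation of arity $I\times J$.

\section{Absorbing sets}\label{abs}

This section contains a quantum counterpart of the Absorption Theorem of \cite{BK12}. The passage through central relations follows the classical arguments of \cite{Zhuk21,BBBKZ}. The sets in Proposition \ref{block} play the role of the cube term blockers of \cite{MMM}.

\begin{defn}
Let $\emptyset\neq B\subset D$ be invariant sets. We say that $B$ \emph{absorbs} $D$ if there is a multioperation $f$ such that $f(x)\subset B$ for every $x\in D^I$ with at most one coordinate outside $B$. The set $D$ is \emph{absorption free} if no proper subset absorbs it.
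\end{defn}

A relation $S\subset D\times D'$ is \emph{subdirect} if it projects onto both $D$ and $D'$. It is \emph{linked} if, in addition, it is connected as a bipartite graph.

\begin{lem}\label{push}
Let $S\subset D\times D'$ be invariant and subdirect. If $B$ absorbs $D$ by means of $f$, then $B+S$ absorbs $D'$ by means of $f$.
\end{lem}

\begin{proof}
Let $y\in(D')^I$ have at most one coordinate outside $B+S$. Choose $x\in D^I$ with $(x,y)\in S^I$ and at most one coordinate outside $B$. Since $S^{-1}$ is invariant, $f(y)\subset f(x)+S\subset B+S$.
\end{proof}

For invariant sets $B\subset D$, a quantum polymorphism $t$ and $i\in I$ define the closed subspace
\[
F_i(t)=\bigl\{\xi\in H_t:t_B(y)\xi=\xi\text{ for all }y\in D^I\text{ with }y_i\in B\bigr\}.
\]

\begin{prop}\label{block}
Let $\emptyset\neq B\subset D$ be invariant, and assume that $B$ does not absorb $D$. If for every quantum polymorphism $t$ the spaces $F_i(t)$ span a dense subspace of $H_t$, then $\bA$ has a decoding.
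\end{prop}

\begin{proof}
First consider binary $t$. We have $F_1(t)\cap F_2(t)=0$, since for a non zero $\xi$ in the intersection $B$ would absorb $D$ by means of $t^\xi$.

More is true: there is a constant $M$, independent of $t$, such that $\|\xi\|\leq M\|\xi+\eta\|$ for $\xi\in F_1(t)$ and $\eta\in F_2(t)$. Otherwise we could find binary $t_n$, unit vectors $\xi_n\in F_1(t_n)$ and vectors $\eta_n\in F_2(t_n)$ with $\|\xi_n+\eta_n\|\to0$. The $t_n$ define a quantum polymorphism on the ultraproduct of the spaces $H_{t_n}$ along a free ultrafilter. The unit vector $(\xi_n)=(-\eta_n)$ would lie in both of its subspaces $F_1$ and $F_2$.

It follows that $F_1(t)+F_2(t)$ is closed, hence equal to $H_t$. The idempotent $e(t)$ with range $F_1(t)$ and kernel $F_2(t)$ has norm at most $M$. Now \eqref{comp} and the invariance of $D$ give
\[
F_1(t)\tens F_1(s)\subset F_1(t\vartriangle s),\qquad
F_1(t)\tens F_2(s)+F_2(t)\tens H_s\subset F_2(t\vartriangle s).
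\]
Therefore $e(t\vartriangle s)=e(t)\tens e(s)$. Composing $t$ with itself repeatedly we obtain $\|e(t)\|^k\leq M$ for all $k$. Thus $\|e(t)\|\leq1$, which means that $F_1(t)\perp F_2(t)$.

For $t$ of any arity and $\sigma:I\to J$ the definition gives
\begin{equation}\label{incl}
F_i(t)\subset F_{\sigma(i)}(t^\sigma).
\end{equation}
Any two indices can be separated by a map to $\{1,2\}$, so the $F_i(t)$ are pairwise orthogonal. Their projections $E_i(t)$ have sum $1$ and lie in the von Neumann algebra generated by $t$. The same holds for $t^\sigma$, so \eqref{incl} forces $E_j(t^\sigma)=\sum_{\sigma(i)=j}E_i(t)$. Hence $U_i(t)=1-2E_i(t)$ is a decoding with $p=2$.
\end{proof}

\begin{prop}\label{centre}
Assume that $\bA$ has no decoding. Let $D,D'$ be absorption free and let $R\subset D\times D'$ be invariant and subdirect. If $a+R=D'$ for some $a\in D$, then $R=D\times D'$.
\end{prop}

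\begin{proof}
The set $C=\{a\in D:a+R=D'\}=\bigcap_{b\in D'}(b+R^{-1})$ is invariant and non empty. We shall show that it absorbs $D$, so that $C=D$. Let $B_1,\ldots,B_m$ be the distinct sets $a+R$ with $a\in D\setminus C$, listed by non decreasing cardinality.

Let $f$ be a multioperation, and let $x\in D^I$ satisfy $x_j\in C$ for all $j\neq i$. For $b\in x_i+R$ the tuple $x$ is $R$-related to $(b,\ldots,b)$. Therefore
\begin{equation}\label{mono}
c+R\supset x_i+R\qquad\text{for all }c\in f(x).
\end{equation}

Fix $k$ and apply Proposition \ref{block} to $B_k\subsetneq D'$. It yields a quantum polymorphism $t$ and a vector $\xi\neq0$ orthogonal to all $F_i(t)$. We claim that for $f_k=t^\xi$ the inclusion \eqref{mono} is strict whenever $x_i+R=B_k$. Indeed, suppose that $c+R=B_k$. Every $y\in(D')^I$ with $y_i\in B_k$ satisfies $(x,y)\in R^I$, so $t_b(y)t_c(x)=0$ for $b\notin B_k$. Hence the range of $t_c(x)$ lies in $F_i(t)$, and $t_c(x)\xi=0$.

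Let $g_0(a)=\{a\}$ and $g_k=f_k*g_{k-1}$. We show by induction that if a tuple $x$ over $D$ has at most one coordinate outside $C$, then
\[
c+R\notin\{B_1,\ldots,B_k\}\qquad\text{for all }c\in g_k(x).
\]
Such a $c$ belongs to $f_k(b)$ for a tuple $b$ with at most one coordinate $b_i$ outside $C$. If there is none, then $c\in C$. Otherwise $b_i+R=B_l$ with $l\geq k$, by the induction hypothesis. By \eqref{mono} and the ordering, an equality $c+R=B_j$ with $j\leq k$ would force $j=l=k$. The claim excludes this. For $k=m$ we conclude that $C$ absorbs $D$ by means of $g_m$.
\end{proof}

\begin{thm}\label{linked}
Assume that $\bA$ has no decoding. If $D,D'$ are absorption free, then the only linked invariant relation $R\subset D\times D'$ is $D\times D'$.
\end{thm}

\begin{proof}
Suppose first that $R\circ R^{-1}=D\times D$. For $\emptyset\neq D_0\subset D$ consider the invariant set $B=\bigcap_{d\in D_0}(d+R)$. Choose $D_0$ maximal with the property that $B$ meets $a+R$ for every $a\in D$. Singletons have this property. The relation
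\[
T=\{(a,a')\in D\times D:(a+R)\cap(a'+R)\cap B\neq\emptyset\}
\]
is invariant and reflexive on $D$, and $d+T=D$ for $d\in D_0$. Proposition \ref{centre} gives $T=D\times D$. Consequently any element of $D$ can be added to $D_0$, so $D_0=D$. Thus $b+R^{-1}=D$ for $b\in B\neq\emptyset$, and Proposition \ref{centre} applied to $R^{-1}$ gives $R=D\times D'$.

In general $Q=R\circ R^{-1}$ is symmetric and reflexive on $D$, and its $2^k$-fold composition is $D\times D$ for some $k$. Applying the case just treated $k$ times we get $Q=D\times D$. One more application ends the proof.
\end{proof}

\section{Latin squares}\label{lat}

Linear equations have no absorbing sets to offer, so a second source of decodings is needed. Throughout this section $\theta$ is an invariant equivalence relation on an invariant set $D$, and $Z=D/\theta$ has at least two elements. The class of $c$ is written $[c]$.

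Call $W\subset Z^3$ a \emph{tripod relation} if there are invariant $R_1,R_2,R_3\subset A\times D$ with
\[
W=\bigl\{([c_1],[c_2],[c_3]):\text{there is }a\in A\text{ with }(a,c_l)\in R_l\text{ for }l=1,2,3\bigr\}.
\]
It is a \emph{Latin square} if any values of any two coordinates extend to exactly one element of $W$.

\begin{prop}\label{latin}
If some tripod relation is a Latin square, then $\bA$ has a decoding.
\end{prop}

\begin{proof}
Let $t$ be a quantum polymorphism. For $\alpha\in Z^I$ and $\gamma\in Z$ put $\bar t_\gamma(\alpha)=t_\gamma(x)$, where $x\in D^I$ represents $\alpha$. By Lemma \ref{resp}\eqref{resp2} this does not depend on $x$.

The set $B=\bigcap_l(D+R_l^{-1})$ is invariant. For $a\in B$ the product of the images of the three sets $a+R_l$ in $Z$ is contained in $W$. Two elements of a Latin square cannot differ in exactly one coordinate, so each image is a single class $\varphi_l(a)$. If $(\alpha^1,\alpha^2,\alpha^3)$ lies coordinatewise in $W$, choose $u\in B^I$ with $\varphi_l(u_i)=\alpha^l_i$ for all $i,l$. Lemma \ref{resp}\eqref{resp2} gives
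\begin{equation}\label{joint}
\bar t_\gamma(\alpha^l)=t_{\varphi_l^{-1}(\gamma)}(u)\qquad(l=1,2,3).
\end{equation}
Since $\alpha^1$ and $\alpha^2$ are arbitrary, all the projections $\bar t_\gamma(\alpha)$ commute. So the projections
\[
E_f(t)=\prod_{\alpha\in Z^I}\bar t_{f(\alpha)}(\alpha)\qquad(f:Z^I\to Z)
\]
have sum $1$, and $E_g(t^\sigma)=\sum_{f^\sigma=g}E_f(t)$. If $E_f(t)\neq0$, then $f$ is idempotent and, by \eqref{joint}, preserves $W$.

It is now enough to find a prime $p$ and numbers $\nu_i(f)\in\ZZ_p$, for all idempotent $f$ preserving $W$, such that
\begin{equation}\label{nu}
\sum_i\nu_i(f)=1,\qquad\nu_j(f^\sigma)=\sum_{\sigma(i)=j}\nu_i(f).
\end{equation}
Indeed, $U_i(t)=\sum_f\zeta^{\nu_i(f)}E_f(t)$ is then a decoding.

The relation $W$ is the graph of a quasigroup operation on $Z$. Fix $e\in Z$. The operation $x+y=(x/e)\cdot(e\backslash y)$ makes $Z$ a loop, not necessarily commutative or associative, with neutral element $0=e\cdot e$. Each of our maps $f$ is a loop homomorphism $Z^I\to Z$. Fix a homomorphism $q$ from $Z$ onto a non trivial simple loop $Q$, and let $\iota_i:Z\to Z^I$ be the inclusion of the $i$-th factor.

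If $Q$ is an abelian group, then $Q=\ZZ_p$ for a prime $p$. Fix $z$ with $q(z)=1$. The numbers $\nu_i(f)=qf\iota_i(z)$ satisfy \eqref{nu}.

Suppose that $Q$ is not an abelian group. The homomorphism $qf$ is onto, so it maps each normal subloop $\iota_i(Z)$ to a normal subloop, that is, to $0$ or onto $Q$. The second case occurs for some $i$, since these subloops generate $Z^I$. For $i\neq j$, elements $a,a'\in\iota_i(Z)$ and $b,b'\in\iota_j(Z)$ satisfy
\[
(a+b)+(a'+b')=(a+a')+(b+b').
\]
If both subloops were mapped onto $Q$, this identity would hold throughout $Q$. Setting $a=b'=0$ would give commutativity and setting $a'=0$ associativity. Hence exactly one $\iota_i(Z)$ is mapped onto $Q$, and $qf$ depends on that coordinate and no other. We take $p=2$ and let $\nu(f)$ be the indicator function of this coordinate.
\end{proof}

\begin{cor}\label{simple}
Assume that $\bA$ has no decoding, that $D$ is absorption free, and that $\theta$ is maximal among the invariant equivalence relations on $D$ other than $D\times D$.
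\begin{enumerate}
\item\label{si1} Let $D'$ be absorption free and let $R\subset D'\times D$ be invariant and subdirect, with $R\circ\theta=R$. Then either $R=D'\times D$, or $R=\{(a,c):\varphi(a)=[c]\}$ for a surjection $\varphi:D'\to Z$.
\item\label{si2} A tripod relation whose three binary projections are $Z^2$ is equal to $Z^3$.
\end{enumerate}
\end{cor}

\begin{proof}
Ad \eqref{si1}. The equivalence relation on $D$ generated by $R^{-1}\circ R$ is a composition power of that relation. So it is invariant, and it contains $\theta$. If it equals $\theta$, we are in the second case. Otherwise it is $D\times D$, so $R$ is linked and Theorem \ref{linked} applies.

Ad \eqref{si2}. Fixing one coordinate of $W$ gives a subdirect relation on $Z$, which we call a slice. Its preimage in $D\times D$ is invariant. By \eqref{si1} each slice is $Z^2$ or the graph of a bijection. By Proposition \ref{latin} they cannot all be graphs. Suppose, say, that the slice with first coordinate $\gamma$ is $Z^2$. Then every slice with fixed second coordinate contains $\{\gamma\}\times Z$, and so equals $Z^2$.
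\end{proof}

\section{Local consistency}\label{loc}

We shall now construct classical solutions by shrinking the sets of possible values step by step. The condition maintained along the way, and the treatment of absorbing sets, are adapted from \cite{BK14}. In the absorption free case Corollary \ref{simple} takes the place of the pointed operations used there.

A \emph{network} on $V$ consists of non empty invariant sets $D_v$ and invariant subdirect relations $S_{vw}\subset D_v\times D_w$, for $v,w\in V$, such that $S_{wv}=S_{vw}^{-1}$ and $S_{vv}$ is the diagonal of $D_v$. A \emph{walk} is a sequence $\wkp=(v_0,\ldots,v_n)$ of variables with $n\geq1$. A \emph{realization} of $\wkp$ from $a_0$ to $a_n$ is a sequence $(a_0,\ldots,a_n)$ with $(a_{l-1},a_l)\in S_{v_{l-1}v_l}$ for all $l$. We write $B+\wkp$ for the set of ends of realizations starting in $B$. Concatenation of walks is written additively.

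For $Y\subset V$, elements $a,b\in D_v$ are \emph{$Y$-connected} if some closed walk at $v$ with variables in $Y$ has a realization from $a$ to $b$. For $v\in Y$ this is an equivalence relation.

\begin{defn}
A network is \emph{Prague} if the following holds for every closed walk $\wkp$ at any $v$, with $Y$ the set of its variables: whenever $a,b\in D_v$ are $Y$-connected, $b\in a+k\wkp$ for some $k\geq1$.
\end{defn}

\begin{rem}\label{prague}
Let $\wkp$ and $Y$ be as above, in a Prague network.
\begin{enumerate}
\item\label{pr1} If $B\subset D_v$ and $B+\wkp\subset B$, then $B$ is a union of classes of $Y$-connectedness.
\item\label{pr2} There is $k_0$ such that $b\in a+k\wkp$ for all $k\geq k_0$ and all $Y$-connected $a,b\in D_v$. Indeed, on each class $\wkp$ defines a strongly connected directed graph. The same is true of every multiple of $\wkp$, so this graph is aperiodic.
\end{enumerate}
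\end{rem}

Suppose that $B_v\subset D_v$ are non empty invariant sets with $B_v+S_{vw}\supset B_w$ for all $v,w$. Then the relations $S_{vw}\cap(B_v\times B_w)$ form a network, which we call a \emph{restriction}. It is \emph{proper} if $B_v\neq D_v$ for some $v$.

\begin{prop}\label{step1}
A Prague network in which some $D_v$ is not absorption free has a proper Prague restriction.
\end{prop}

\begin{proof}
Fix a multioperation $f$, of arity $\{1,\ldots,n\}$, witnessing a proper absorption. Consider the pairs $(v,B)$ in which $B\subsetneq D_v$ absorbs $D_v$ by means of $f$. Draw an arrow from $(v,B)$ to $(w,B+S_{vw})$ whenever $B+S_{vw}\neq D_w$. By Lemma \ref{push} the latter is again such a pair. Let $\mathcal K$ be a strongly connected component with no outgoing arrows.

If $(v,B)$ and $(v,B')$ lie in $\mathcal K$, then $B+\wkp=B'$ and $B'+\wkq=B$ for some closed walks $\wkp,\wkq$. Remark \ref{prague}\eqref{pr1} applied to $\wkp+\wkq$ gives $B'\subset B$, and by symmetry $B=B'$. So we may put $B_v=B$ if $(v,B)\in\mathcal K$, and $B_v=D_v$ if $v$ does not occur in $\mathcal K$. Each set $B_v+S_{vw}$ is $B_w$ or $D_w$. We thus have a proper restriction, and every $B_v$ absorbs $D_v$ by means of $f$.

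Let $\wkp$ be a closed walk at $v$ with set of variables $Y$, and let $a,b\in B_v$ be $Y$-connected in the restriction. In the restriction, follow multiples of $\wkp$ forward from $a$ and backward from $b$. By finiteness we reach elements $a'$ and $b'$, respectively, each of which some multiple of $\wkp$ leads back to itself within the restriction. They are $Y$-connected. By Remark \ref{prague}\eqref{pr2} there is $m$ such that $m\wkp$ has realizations from $a'$ to $a'$ and from $b'$ to $b'$ in the restriction, and one from $a'$ to $b'$ in the original network.

Form an array with $n$ rows, each a realization of $nm\wkp$. The $i$-th row consists of $i-1$ loops at $a'$, the passage from $a'$ to $b'$, and $n-i$ loops at $b'$. Each column has at most one entry outside the restriction, so $f$ maps it to a subset of the restriction. The first column is mapped to $\{a'\}$ and the last to $\{b'\}$. By the definition of a multioperation we can successively choose related elements from the images of the columns. This gives a realization from $a'$ to $b'$ in the restriction, and hence one of a multiple of $\wkp$ from $a$ to $b$.
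\end{proof}

\begin{prop}\label{step2}
Assume that $\bA$ has no decoding. A Prague network in which all $D_v$ are absorption free, and not all are singletons, has a proper Prague restriction.
\end{prop}

\begin{proof}
Choose a variable $o$ with $|D_o|>1$. Choose $\theta$ on $D=D_o$ as in Corollary \ref{simple}, and put $Z=D/\theta$. By Corollary \ref{simple}\eqref{si1} each relation $R_w=S_{wo}\circ\theta$ either equals $D_w\times D$ or is given by a surjection $\varphi_w:D_w\to Z$. Let $X$ be the set of variables of the second kind. It contains $o$. We call $\varphi_w(a)$ the \emph{label} of $a$. We shall need two facts.
\begin{itemize}
\item[(a)] If $w,w'\in X$ and $(a,b)\in S_{ww'}$, then $a$ and $b$ have the same label.
\item[(b)] If $w\in X$ and $y\notin X$, then every $b\in D_y$ has neighbours in $D_w$ with all labels.
\end{itemize}

For (a), note that the walk $(o,w,o,w',o)$ maps each $\theta$-class into itself. By Remark \ref{prague}\eqref{pr1} so does $(o,w,w',o)$, which proves the claim. If (b) fails, apply Corollary \ref{simple}\eqref{si1} to $S_{yw}\circ R_w$. We find that all neighbours in $D_w$ of any element of $D_y$ have one label. Then $(o,w,y,w,o)$ maps each $\theta$-class into itself, hence so does $(o,y,o)$. This contradicts $R_y=D_y\times D$.

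Fix a label $0\in Z$. Put $B_w=\varphi_w^{-1}(0)$ for $w\in X$ and $B_w=D_w$ otherwise. These sets are invariant, and by (a) and (b) they define a proper restriction.

Let $\wkp$ be a closed walk at $v$ with set of variables $Y$, and let $a,b\in B_v$ be $Y$-connected. If $Y\subset X$, then by (a) any realization of $k\wkp$ from $a$ to $b$ stays in the restriction, and we are done.

Assume that $Y\not\subset X$. Take $k_0$ from Remark \ref{prague}\eqref{pr2} and let $k=3k_0+4$. A \emph{run} of $k\wkp$ is a maximal interval of positions occupied by variables from $X$. By (a) a realization has constant label along a run. For realizations from $a$ to $b$, a run containing the first or the last position has label $0$. Number the other runs $1,\ldots,n$, and let $W\subset Z^n$ be the set of label sequences of realizations of $k\wkp$ from $a$ to $b$ in the original network. It suffices to prove that $W=Z^n$, for then $W$ contains $(0,\ldots,0)$.

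First, the labels of any two runs (or fewer) can be prescribed at will. A run meets at most two consecutive copies of $\wkp$, so there is a block of $k_0$ consecutive copies which avoids the chosen runs. Realize the walk forward from $a$ up to this block, and backward from $b$ down to it. By (b) we can enter the chosen runs with the prescribed labels. The two elements of $D_v$ so reached are $Y$-connected, and therefore the block has a realization joining them.

Now suppose that $W\neq Z^n$. Choose a minimal set of coordinates on which some sequence of labels is missing from the projection of $W$. It has at least three elements. Fix all but three of these coordinates according to the missing sequence, and project onto the remaining three. We get $W'\subsetneq Z^3$, and by minimality all binary projections of $W'$ are $Z^2$.

The relation $W'$ is a tripod relation. To see this, pick one position in each of the three runs, with variables $w_1,w_2,w_3$ in this order. These positions cut the walk into four segments. Since the fixed labels and the end points $a,b$ are imposed by invariant sets, the triples $(c_1,c_2,c_3)$ that can occupy the three positions are described by conditions
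\[
c_1\in C_1,\qquad(c_2,c_1)\in T_1,\qquad(c_2,c_3)\in T_3,\qquad c_3\in C_3,
\]
with $C_1,C_3,T_1,T_3$ invariant. So $W'$ is defined by the three invariant relations
\[
\bigl(T_1\cap(A\times C_1)\bigr)\circ R_{w_1},\qquad R_{w_2},\qquad\bigl(T_3\cap(A\times C_3)\bigr)\circ R_{w_3}.
\]
This contradicts Corollary \ref{simple}\eqref{si2}.
\end{proof}

\begin{thm}\label{cons}
If $\bA$ has no decoding, then every instance accepted by the consistency test has a classical solution.
\end{thm}

\begin{proof}
The test produces invariant relations. They form the largest family, contained in the initial one, with $S_{vw}\subset S_{vz}\circ S_{zw}$ for all $v,w,z$. In particular $S_{wv}=S_{vw}^{-1}$. Let $D_v$ be the projection of $S_{vv}$. The inclusions $S_{vw}\subset S_{vv}\circ S_{vw}$ and $S_{vv}\subset S_{vw}\circ S_{wv}$ show that we have a network.

By induction on length, if $(a,b)\in S_{vw}$, then every walk from $v$ to $w$ has a realization from $a$ to $b$. Let $\wkp$ be a closed walk at $v$. Any closed walk at $v$ which uses only variables of $\wkp$ is a subsequence of some $k\wkp$, with the same end points. Filling in the gaps of its realization we see that the network is Prague.

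Propositions \ref{step1} and \ref{step2} allow us to pass to proper Prague restrictions until all $D_v$ are singletons. These singletons form a solution.
\end{proof}

We can now state the dichotomy.

\begin{thm}\label{main}
Let $\bA$ be any template with constants and let $\cN$ be any of the four models.
\begin{enumerate}
\item\label{m1} If $\bA$ has bounded width, then $\CSP_\cN(\bA)$ consists of the classically solvable instances and is decidable in polynomial time.
\item\label{m2} If $\bA$ does not have bounded width, then $\CSP_\cN(\bA)$ is undecidable.
\end{enumerate}
For binary $\bA$ both statements hold also for $\CSP^w_\cN(\bA)$.
\end{thm}

\begin{proof}
By Proposition \ref{bin} it is enough to consider weak solutions for binary templates.

Ad \eqref{m1}. An instance with a weak solution is accepted by the consistency test. An accepted instance has a classical solution by Theorem \ref{bw}.

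Ad \eqref{m2}. By Theorem \ref{bw} some accepted instance has no classical solution. Theorem \ref{cons} provides a decoding, and Proposition \ref{hard} applies.
\end{proof}

\begin{cor}
A template with constants has an instance with a finite dimensional quantum solution and no classical solution if and only if it does not have bounded width.
\end{cor}

\begin{proof}
This follows from Theorem \ref{main}, because classical solvability is decidable.
\end{proof}

\section{Remarks on templates without constants}\label{rem}

In Sections \ref{pol}--\ref{loc}, up to Theorem \ref{cons}, the constants served only to make singletons invariant. This says that the quantum semigroup of all maps $A\to A$ preserving the relations, a quantum subsemigroup of the one constructed in \cite{Sol}, is trivial. For every binary template with this property we thus obtain the same alternative: either $\CSP^w_\cN(\bA)$ is undecidable, or it is solved by the consistency test.

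Some assumption of this kind is necessary. Let $\cL$ be the Mermin--Peres magic square, a system over $\ZZ_2$ with an operator solution in $M_4$ and no classical solution. Let $\bB$ be the template on the set of pairs $(v,c)$, where $v$ is a variable of $\cL$ and $c\in\ZZ_2$. For each equation, with variables $v_1,v_2,v_3$, it has one relation, consisting of the triples $((v_1,c_1),(v_2,c_2),(v_3,c_3))$ which satisfy that equation.

In an instance of $\bB$ each constraint prescribes the first coordinates of the values of its variables. If two prescriptions conflict, there is no quantum solution. If none do, we get one in $M_4$ by assigning to each constrained variable the spectral measurement of the corresponding operator of the magic square. Hence $\CSP_\cN(\bB)$ is decidable in polynomial time. On the other hand, $\cL$ itself is an instance with a quantum solution and no classical one, so $\bB$ does not have bounded width (\cite{BZ,Cia}). The classical core of $\bB$ has the same solvable instances, classical and quantum. By Theorem \ref{main}, adding constants to this core turns a polynomial time entangled problem into an undecidable one.

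Bounded width is therefore not the dividing line for templates without constants. We do not know whether every such template has an entangled problem which is either solvable in polynomial time or undecidable.

\end{document}
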